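# Orbit equivalence of Markov shifts in the continuous category

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $(X,T)$ and $(Y,S)$ be irreducible two-sided shifts of finite type, and assume that some homeomorphism of $X$ onto $Y$ carries every $T$-orbit onto an $S$-orbit. Nothing is assumed about the cocycles. We prove that $T$ is shift equivalent to $S$ or to $S^{-1}$. In particular, after replacing $S$ by its inverse if necessary, $T^n$ and $S^n$ are conjugate for all large $n$. The same conclusion follows from an isomorphism of the unital ordered cohomology groups, or of the crossed product $C^*$-algebras.

## Section 1. Introduction

Homeomorphisms $T$ of $X$ and $S$ of $Y$ are **topologically orbit equivalent** if there is a homeomorphism $\varphi:X\to Y$ which takes each $T$-orbit onto an $S$-orbit. By Dye's theorem [D], the measurable version of this relation does not distinguish between ergodic automorphisms of non-atomic standard probability spaces. Hamachi and Keane [HK] found that for the binary and ternary odometers the equivalence can be made continuous off a null set, and Roychowdhury and Rudolph [RR] treated Markov chains. Del Junco and Şahin [JS] proved the general statement: ergodic homeomorphisms of Polish spaces preserving non-atomic probabilities are topologically orbit equivalent on suitable invariant $G_\delta$ sets of full measure. So every obstruction to topological orbit equivalence is carried by a null set. What can that set carry?

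For minimal homeomorphisms of the Cantor set this was answered by Giordano, Putnam and Skau [GPS]. For Markov shifts it is an old open problem; see [BH] and [B2, Section 23]. The central question is whether orbit equivalent irreducible shifts of finite type must be *flip conjugate*, meaning that $T$ is conjugate to $S$ or to $S^{-1}$. Boyle [B1] proved this when the cocycle $k$ defined by $\varphi(Tx)=S^{k(x)}\varphi(x)$ is bounded; see also [BT]. Without that assumption, Boyle and Handelman [BH] proved that $T$ and $S$ are flow equivalent. They also have the same zeta function, because $\varphi$ preserves the sizes of finite orbits. To our knowledge no further invariant has been found since.

Square matrices $A$ and $B$ are **shift equivalent** over $\mathbb Z_+$ (or $\mathbb Z$) if there are $\ell\ge1$ and matrices $U,V$ over $\mathbb Z_+$ (or $\mathbb Z$) with
$$AU=UB,\qquad VA=BV,\qquad UV=A^\ell,\qquad VU=B^\ell .$$
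Two shifts of finite type are shift equivalent if they are conjugate to the edge shifts of matrices which are shift equivalent over $\mathbb Z_+$. This relation is due to Williams [W]. It is decidable [KR1], and the first irreducible shifts which are shift equivalent but not conjugate were found only much later, by Kim and Roush [KR2].

**Theorem 1.** *Let $(X,T)$ and $(Y,S)$ be irreducible shifts of finite type which are topologically orbit equivalent. Then $T$ is shift equivalent to $S$ or to $S^{-1}$.*

The alternative is unavoidable, since $S$ and $S^{-1}$ have the same orbits. Replace $S$ by its inverse if necessary. Then the theorem implies that $T$ and $S$ have isomorphic dimension groups, and that $T^n$ is conjugate to $S^n$ for all large $n$. In the mixing case, a theorem of Ashley [A] then shows that each of $T$ and $S$ is an almost everywhere one-to-one factor of the other.

In Section 3 we reach the same conclusion from the ordered cohomology group and from the crossed product (Theorem 3). We also classify mixing shifts of finite type completely up to orbit equivalence of all large powers (Theorem 4).

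Theorem 1 is strictly stronger than the earlier necessary conditions. Consider
$$A=\begin{pmatrix}6&1\\1&0\end{pmatrix},\qquad B=\begin{pmatrix}4&3\\3&2\end{pmatrix}.$$
Both have zeta function $(1-6t-t^2)^{-1}$ and Bowen–Franks group $\mathbb Z/6$, so their shifts are flow equivalent by [F]. The matrices are symmetric and unimodular, so an orbit equivalence would make them similar over $\mathbb Z$, by Theorem 1. Now $v$ and $Av$ form a basis of $\mathbb Z^2$ when $v=(1,0)$. For $v=(a,b)$, however, $3\det(v,Bv)=(3a-b)^2-10b^2$, and this is never $\pm3$ modulo $5$. Hence the two shifts are not orbit equivalent.

The proof starts from an idea of [BH]: an orbit equivalence preserves zeta functions weighted by locally constant functions. We choose $n^2$ weights for which the reciprocal of the zeta function of $S$ is the determinant of the *generic* $n\times n$ matrix. The shift $T$ then supplies a second matrix with the same determinant. Such a matrix has only three possible cokernels, and specializing the weights gives the theorem.

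The polynomial presentations in Lemma 2 are standard; see [BW]. Over a field, Lemma 3 is a known consequence of Bruns's computation of the class group of a determinantal ring; see [BV] and [BL]. We include the deduction because we need coefficients in $\mathbb Z[t,t^{-1}]$.

We do not prove flip conjugacy, and that question remains open. What is left of it lies in the gap between shift equivalence and conjugacy. Are the shifts of [KR2] orbit equivalent? Is every mixing shift of finite type with the zeta function of a full shift orbit equivalent to that full shift? One may also ask how small the set discarded in [JS] can be for Markov shifts. Is it enough to discard the periodic points?

## Section 2. Proof of Theorem 1

The proof uses only the periodic orbits. If $\gamma$ is a periodic orbit, $|\gamma|$ denotes its cardinality. For $f\in C(X,\mathbb Z)$ we write $f(\gamma)=\sum_{x\in\gamma}f(x)$.

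**Definition.** A **matching** between $(X,T)$ and $(Y,S)$ is a bijection $\gamma\mapsto\gamma'$ from the periodic orbits of $T$ onto those of $S$ such that $|\gamma'|=|\gamma|$ and the two sets of functions
$$\{\gamma\mapsto f(\gamma): f\in C(X,\mathbb Z)\},\qquad \{\gamma\mapsto g(\gamma'): g\in C(Y,\mathbb Z)\}$$
coincide.

**Theorem 2.** *If there is a matching between irreducible shifts of finite type $(X,T)$ and $(Y,S)$, then $T$ is shift equivalent to $S$ or to $S^{-1}$.*

An orbit equivalence $\varphi$ gives a matching: put $\gamma'=\varphi(\gamma)$ and let $g$ correspond to $f=g\circ\varphi$. So Theorem 2 implies Theorem 1.

It suffices to prove Theorem 2 for mixing shifts. Indeed, matched shifts have the same period $p$, which is the greatest common divisor of the numbers $|\gamma|$. They are towers of constant height $p$ over mixing shifts of finite type $(X_0,T^p)$ and $(Y_0,S^p)$. Periodic orbits of a tower correspond to those of its base, with cardinalities divided by $p$. The sets of functions in the definition are unchanged, since a function on the tower can be summed along columns and a function on the base can be extended by zero. Hence the bases are matched.

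If $A_0$ presents a base, the tower is presented by the cyclic block matrix having one block $A_0$ and $p-1$ identity blocks. A shift equivalence $(U,V)$ of lag $\ell$ between bases therefore gives one of lag $p\ell$ between towers, by repeating $U$ and $V$ along the diagonal. Finally, the inverse of a tower is the tower over the inverse of its base. This completes the reduction.

Put $K=\mathbb Z[t,t^{-1}]$. The **dimension module** of a square integer matrix $A$ is the $K$-module
$$\mathcal D(A)=\operatorname{coker}(I-tA).$$
We use the following standard facts, for which see [LM, Chapters 6 and 7] and [BW].

- Integer matrices are shift equivalent over $\mathbb Z$ if and only if their dimension modules are isomorphic.
- Primitive matrices which are shift equivalent over $\mathbb Z$ are shift equivalent over $\mathbb Z_+$.
- The polynomial $\det(I-tA)$ and the isomorphism classes of $\mathcal D(A)$ and $\mathcal D(A^{\mathsf T})$ depend only on the conjugacy class of the edge shift of $A$. The transpose $A^{\mathsf T}$ presents the inverse shift.

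**Lemma 1.** *Let $(X,T)$ be an irreducible shift of finite type, and let $f\in C(X,\mathbb Z)$ satisfy $f(\gamma)\ge0$ for every periodic orbit $\gamma$. Then $f+k-k\circ T\ge0$ for some $k\in C(X,\mathbb Z)$.*

**Proof:** Present $X$ as an edge shift in which $f(x)$ depends only on the edge $x_0$, and fix a vertex $o$. Let $k(v)$ be the least sum of $f$ along a path from $o$ to $v$. The minimum exists because deleting a closed subpath does not increase the sum. For an edge $e$ from $v$ to $w$ we have $k(w)\le k(v)+f(e)$. Take $k(x)$ to be the value of $k$ at the initial vertex of $x_0$. ∎

A **graph with lengths** is a finite directed graph in which each edge $e$ is given a positive integer $\ell(e)$. Its **subdivision** is obtained by replacing each $e$ by a path of $\ell(e)$ edges through new vertices. We say that a graph with lengths presents a shift if that shift is conjugate to the edge shift of the subdivision.

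**Lemma 2.** *Every irreducible shift of finite type is presented by a graph with lengths which has an edge from $i$ to $j$ for all vertices $i$ and $j$, including $i=j$.*

**Proof:** Start with a strongly connected graph presenting the shift, and let $\mathcal V$ be a minimal set of vertices meeting every cycle. There are only finitely many paths which start and end in $\mathcal V$ and do not meet $\mathcal V$ in between. Take these, with their lengths, as the edges of a graph on $\mathcal V$. It presents the same shift, since a bi-infinite path can be cut at its visits to $\mathcal V$. The new graph is strongly connected. By minimality, each vertex of $\mathcal V$ lies on a cycle avoiding the rest of $\mathcal V$, so each vertex of the new graph has a loop.

Suppose there are edges from $i$ to $j$ and from $j$ to $k$, but none from $i$ to $k$. Then $i\ne j$. Remove one edge $e$ from $i$ to $j$. For every edge $e'$ leaving $j$, insert an edge of length $\ell(e)+\ell(e')$ from $i$ to the terminal vertex of $e'$.

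The edge $e$ cannot follow itself. Thus merging every occurrence of $e$ with the following edge is a bijection from the old bi-infinite paths onto the new ones, and it defines a conjugacy of the subdivided shifts. There is now an edge from $i$ to $k$. There is still an edge from $i$ to $j$, because $j$ has a loop, so no adjacency has been lost.

After finitely many such steps the adjacency relation is transitive. By strong connectivity it then contains all pairs. ∎

The next lemma is the algebraic core of the proof.

**Lemma 3.** *Let $W=(w_{ij})$ be an $n\times n$ matrix of indeterminates over $K$, and let $R=K[w_{ij}]$. If $N$ is a square matrix over $R$, of any size, with $\det N=\det W$, then $\operatorname{coker}N$ is isomorphic as an $R$-module to one of*
$$\operatorname{coker}W,\qquad \operatorname{coker}W^{\mathsf T},\qquad R/(\det W).$$

**Proof:** Put $\bar R=R/(\det W)$. If $n=1$ then $\bar R=K$ is a unique factorization domain. For $n\ge2$ we use the following theorem on determinantal rings [BV, (6.3) and (8.4)], which applies because $K$ is a Noetherian unique factorization domain.

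> The ring $\bar R$ is a normal domain. The maximal minors of the first $n-1$ rows of $W$ generate a prime ideal $\mathfrak p$ of height one in $\bar R$, and those of the first $n-1$ columns generate a prime ideal $\mathfrak q$ of height one. The divisor class group of $\bar R$ is infinite cyclic, generated by $[\mathfrak p]=-[\mathfrak q]$.

Let $M=\operatorname{coker}N$. It is annihilated by $\det N$, so it is an $\bar R$-module. Since $\det N\ne0$, the matrix $N$ is a free resolution of $M$ of length one over the regular ring $R$. The Auslander–Buchsbaum formula gives
$$\operatorname{depth}M_{\mathfrak r}\ge\dim R_{\mathfrak r}-1=\dim\bar R_{\mathfrak r}$$
for every prime $\mathfrak r$ containing $\det W$. Thus $M$ is a maximal Cohen–Macaulay $\bar R$-module. Since $\bar R$ is normal, $M$ is torsion-free and reflexive [BrH, Proposition 1.4.1].

The localization of $R$ at $(\det W)$ is a discrete valuation ring with uniformizer $\det N$. By the Smith normal form, the localization of $M$ there has length one. So $M$ has rank one over $\bar R$. It is therefore isomorphic to a divisorial ideal, and its isomorphism type is determined by its divisor class.

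If $n=1$ this gives $M\cong\bar R$. Assume $n\ge2$. Then $M$ is isomorphic to a symbolic power $\mathfrak p^{(k)}$ or $\mathfrak q^{(k)}$ with $k\ge0$. We claim that $k\le1$. By symmetry we may suppose that $M\cong\mathfrak p^{(k)}$.

Let $\kappa=\mathbb Q(t)$. Make $\kappa$ an $\bar R$-algebra by evaluating $W$ at
$$E=\operatorname{diag}(1,\dots,1,0,0).$$
We compute the dimension $c$ of $M\otimes\kappa$ in two ways.

First, $c$ is the corank of the evaluated matrix $N(E)$. After row operations with coefficients in $\kappa$, there are $c$ rows of $N$ which vanish at $E$. Hence the polynomial $\det N$ vanishes at $E$ to order at least $c$. But $\det W$ vanishes there to order exactly two. So $c\le2$.

For the second computation write
$$W=\begin{pmatrix}W_1&W_2\\W_3&W_4\end{pmatrix},\qquad \delta=\det W_1,\qquad (z_{ij})=W_4-W_3W_1^{-1}W_2,$$
where $W_4$ is $2\times2$. (If $n=2$ then $\delta=1$ and $(z_{ij})=W$.) At $E$ we have $\delta=1$ and $z_{ij}=0$. Let $L$ be the domain generated over $K$ by $\delta^{-1}$ and the entries of $W_1,W_2,W_3$. Row and column operations give
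$$\bar R[\delta^{-1}]=L[z_{11},z_{12},z_{21},z_{22}]/(z_{11}z_{22}-z_{12}z_{21}),$$
and they show that $\mathfrak p$ becomes $(z_{11},z_{12})$ in this ring.

The substitution $z_{ij}=a_ib_j$ identifies $\bar R[\delta^{-1}]$ with the subring of $L[a_1,a_2,b_1,b_2]$ spanned by the monomials having the same degree in the $a$'s as in the $b$'s. In this subring $\mathfrak p^k$ consists exactly of the elements divisible by $a_1^k$. For $k\ge1$ it is thus the contraction of a primary ideal, so it is primary and equals the localization of $\mathfrak p^{(k)}$.

The quotient of $\mathfrak p^k$ by $(z_{11},z_{12},z_{21},z_{22})\mathfrak p^k$ is free over $L$, with basis $a_1^kb_1^jb_2^{k-j}$ for $0\le j\le k$. Therefore $c=k+1$, and the claim follows.

We have shown that $M$ is isomorphic to $\bar R$, $\mathfrak p$ or $\mathfrak q$. It remains to identify the last two modules. The last row of the adjugate of $W$ annihilates the columns of $W$ modulo $\det W$, and its entries generate $\mathfrak q$. It therefore defines a surjection $\operatorname{coker}W\to\mathfrak q$. The first part of the proof, applied to $N=W$, shows that $\operatorname{coker}W$ is torsion-free of rank one over $\bar R$. As $\mathfrak q\ne0$, the surjection is an isomorphism. In the same way $\operatorname{coker}W^{\mathsf T}\cong\mathfrak p$. ∎

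**Lemma 4.** *Suppose there is a matching between irreducible shifts of finite type $(X,T)$ and $(Y,S)$, presented by matrices $A$ and $B$. Then $\det(I-tA)=\det(I-tB)$. If $d$ denotes this polynomial, then $\mathcal D(A)$ is isomorphic to one of*
$$\mathcal D(B),\qquad \mathcal D(B^{\mathsf T}),\qquad K/dK .$$

**Proof:** The statement does not depend on the presentations. So we may take $B$ to be the adjacency matrix of the subdivision of a graph given by Lemma 2. Let $1,\dots,n$ be the vertices of that graph before subdivision, and define an $n\times n$ matrix $P$ by
$$P_{ij}=\sum_{e:\,i\to j}t^{\ell(e)} .$$
For each pair $(i,j)$ choose one edge $e_{ij}$ from $i$ to $j$. Let $g_{ij}(y)$ be $1$ if $y_0$ is the first edge of the path which replaces $e_{ij}$, and $0$ otherwise.

Introduce indeterminates $u_{ij}$ and put $R=K[u_{ij}]$. Let $B(u)$ be the adjacency matrix of the subdivision, with the first edge of the path replacing $e_{ij}$ weighted by $u_{ij}$ and all other edges weighted by $1$.

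The new vertices of the subdivision span no cycle. The corresponding diagonal block of $I-tB(u)$ is therefore unipotent, and so it is invertible over $R$. Its Schur complement is the $n\times n$ matrix $W$ with entries
$$w_{ij}=(I-P)_{ij}+t^{\ell(e_{ij})}(1-u_{ij}).$$
It follows that $\det(I-tB(u))=\det W$. Setting every $u_{ij}$ equal to $1$, the same elimination gives
$$d=\det(I-P),\qquad \mathcal D(B)\cong\operatorname{coker}(I-P),\qquad \mathcal D(B^{\mathsf T})\cong\operatorname{coker}(I-P^{\mathsf T}),\tag{1}$$
where $d=\det(I-tB)$.

Since $t$ is a unit of $K$, passing from the $u_{ij}$ to the $w_{ij}$ is an invertible affine change of variables. Thus $R=K[w_{ij}]$, and $W$ is a matrix of indeterminates over $K$.

The matching provides $f_{ij}\in C(X,\mathbb Z)$ with $f_{ij}(\gamma)=g_{ij}(\gamma')$ for all $\gamma$. Adding a coboundary does not change these sums, so by Lemma 1 we may assume $f_{ij}\ge0$. Choose the presentation $A$ so that every $f_{ij}(x)$ depends only on the edge $x_0$. Let $A(u)$ be the adjacency matrix in which an edge $e$ has weight $\prod_{i,j}u_{ij}^{f_{ij}(e)}$. Its entries lie in $R$.

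The Euler product for the weighted zeta function gives the following identities of formal power series in $t$:
$$
\begin{aligned}
\det(I-tA(u))&=\prod_\gamma\Big(1-t^{|\gamma|}\prod_{i,j}u_{ij}^{f_{ij}(\gamma)}\Big)\\
&=\prod_{\gamma'}\Big(1-t^{|\gamma'|}\prod_{i,j}u_{ij}^{g_{ij}(\gamma')}\Big)=\det(I-tB(u))=\det W .
\end{aligned}
$$
Here the first and third equalities follow from $\log\det(I-tC)=-\sum_{m\ge1}t^m\operatorname{tr}(C^m)/m$ by grouping periodic points into orbits. Putting $u_{ij}=1$ gives $\det(I-tA)=d$.

Now apply Lemma 3 to $N=I-tA(u)$. Its cokernel is isomorphic to $\operatorname{coker}W$, $\operatorname{coker}W^{\mathsf T}$ or $R/(\det W)$. Tensor this isomorphism with $K$, along the $K$-algebra map $R\to K$ which sends every $u_{ij}$ to $1$. Cokernels commute with tensor products, and this map sends $N$ to $I-tA$ and $W$ to $I-P$. In view of (1), we obtain the three alternatives of the lemma. ∎

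We can now finish the proof of Theorem 2. Let $T$ and $S$ be mixing, presented by primitive matrices $A$ and $B$. The inverse of a matching is a matching, so Lemma 4 applies in both directions.

If in either direction one of the first two alternatives holds, then $A$ is shift equivalent over $\mathbb Z$ to $B$ or to $B^{\mathsf T}$. Here we use that transposing both matrices preserves shift equivalence. Otherwise the third alternative holds in both directions, and then
$$\mathcal D(A)\cong K/dK\cong\mathcal D(B).$$
So in every case $A$ is shift equivalent over $\mathbb Z$ to $B$ or to $B^{\mathsf T}$. The matrices are primitive, so the equivalence can be taken over $\mathbb Z_+$. This proves Theorem 2, and with it Theorem 1. ∎

## Section 3. Cohomology, crossed products and powers

The **ordered cohomology group** of $(X,T)$ is
$$H(T)=C(X,\mathbb Z)/\{k-k\circ T:k\in C(X,\mathbb Z)\}.$$
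Its positive cone consists of the classes of non-negative functions, and its distinguished unit is the class of the constant $1$. Boyle and Handelman [BH] proved that for irreducible shifts of finite type the ordered group, without its unit, is a complete invariant of flow equivalence. We show that with the unit it determines the shift up to shift equivalence and inversion.

**Theorem 3.** *Let $(X,T)$ and $(Y,S)$ be irreducible shifts of finite type. Each of the following conditions implies that $T$ is shift equivalent to $S$ or to $S^{-1}$.*

*(a) Some homeomorphism of $X$ onto $Y$ carries the set of $T$-invariant probabilities onto the set of $S$-invariant probabilities.*

*(b) There is an isomorphism of ordered groups $H(S)\to H(T)$ which preserves the unit.*

*(c) The $C^*$-algebras $C(X)\rtimes_T\mathbb Z$ and $C(Y)\rtimes_S\mathbb Z$ are isomorphic.*

**Proof:** By Theorem 2 it is enough to find a matching.

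A homeomorphism as in (a) preserves ergodic measures, which are the extreme points, and it preserves atoms. Hence it maps the periodic orbits of $T$ bijectively onto those of $S$, and this gives a matching as before.

Let $\theta$ be an isomorphism as in (b). Integration identifies the $T$-invariant probabilities with the positive homomorphisms $H(T)\to\mathbb R$ which send the unit to $1$, and likewise for $S$. So there is an affine bijection $\mu\mapsto\mu'$ between the sets of invariant probabilities, satisfying
$$\int g\,d\mu'=\int f\,d\mu\qquad\text{whenever }[f]=\theta[g].$$
It preserves ergodicity and the group of values $\{\int f\,d\mu:f\in C(X,\mathbb Z)\}$.

An ergodic measure is either uniform on a periodic orbit $\gamma$ or non-atomic. In the first case its group of values is $|\gamma|^{-1}\mathbb Z$. In the second case the group is dense in $\mathbb R$, since there are clopen sets of arbitrarily small positive measure. We thus obtain a bijection $\gamma\mapsto\gamma'$ with $|\gamma'|=|\gamma|$. Multiplying the displayed equation by $|\gamma|$ gives $g(\gamma')=f(\gamma)$. Since $\theta$ is onto, this bijection is a matching.

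Finally, (c) implies (b). By the exact sequence of [PV], the inclusion of $C(X)$ identifies $H(T)$ with $K_0(C(X)\rtimes_T\mathbb Z)$, preserving the unit. A tracial state of the crossed product restricts to an invariant probability on $X$, and every invariant probability arises in this way. The trace acts on $H(T)$ by integration against that probability. By Lemma 1, the positive cone of $H(T)$ is exactly the set of classes on which all tracial states are non-negative. An isomorphism of the algebras therefore induces an isomorphism as in (b). ∎

For large powers, the necessary condition of Theorem 1 is also sufficient.

**Theorem 4.** *For mixing shifts of finite type $(X,T)$ and $(Y,S)$ the following are equivalent.*

*(a) $T^n$ and $S^n$ are topologically orbit equivalent for all sufficiently large $n$.*

*(b) $T$ is shift equivalent to $S$ or to $S^{-1}$.*

*In particular, by [KR1], condition (a) is decidable from presenting matrices.*

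**Proof:** Shift equivalence implies conjugacy of all large powers [LM, Theorem 7.5.15], so (b) implies (a).

For the converse we combine Theorem 1 with the usual argument for descending from a power. Let $A$ and $B$ present $T$ and $S$, and let $\chi$ be the product of their characteristic polynomials. Choose a prime $n$ so large that $T^n$ and $S^n$ are orbit equivalent and distinct roots of $\chi$ have distinct $n$-th powers. By Theorem 1, after replacing $B$ by $B^{\mathsf T}$ if necessary, there is a shift equivalence $(U,V)$ over $\mathbb Z_+$ from $A^n$ to $B^n$. Let $\ell$ be its lag.

Let $m\ge\deg\chi$ be a multiple of $n$. The map $x\mapsto x^n$ is injective on the roots of $\chi$ and locally invertible at each non-zero root. Hermite interpolation therefore gives $q\in\mathbb C[x]$ with
$$q(x^n)\equiv x^{m+1}\pmod\chi ;$$
at zero we simply require $q$ to vanish to high order. Consequently
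$$A^{m+1}U=q(A^n)U=Uq(B^n)=UB^{m+1}.$$
Also $A^mU=UB^m$, because $n$ divides $m$. Thus $U'=A^mU$ satisfies $AU'=U'B$. Similarly $V'=VA^m$ satisfies $V'A=BV'$. Both matrices are non-negative and integral, and
$$U'V'=A^{2m+n\ell},\qquad V'U'=B^{2m+n\ell}.$$
So $A$ and $B$ are shift equivalent over $\mathbb Z_+$. ∎
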